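\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\tail}{\mathbf t}
\newcommand{\Qw}{Q_{\rm wall}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Oscillation at blow-up and towers of every length]{Conformal oscillation at a blow-up time and concentric towers of every length for the three-dimensional quintic wave equation}
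\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct three families of smooth solutions of the focusing energy-critical wave equation in three dimensions. First, every nondegenerate sign-changing stationary state generates a one-bubble solution whose rescaled profile has a continuum of pairwise dissimilar limits. This happens at infinite time, and also at a finite blow-up time from smooth compactly supported data. Fixed-profile soliton resolution therefore fails for Type~II blow-up. Second, for every $J$ there is a global solution without radiation that consists of $J$ concentric bubbles, at scales of order $t^{1-5^{j-1}}$. Third, for every $J$ there is a Type~II blow-up from smooth compactly supported data with $J$ concentric bubbles, at scales of order $(T-t)^{1+3\cdot5^{j-1}}$. The towers use the Hopf profiles of Chen, Holmer and Shen, who obtained two bubbles.
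\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

This paper concerns real solutions of
\begin{equation}\label{wave}
 \Box u=u^5,\qquad \Box=\partial_t^2-\Delta,\qquad
 \vec u=(u,u_t)\in\cH=\dot H^1(\R^3)\times L^2(\R^3),
\end{equation}
that stay bounded in $\cH$ up to the end $T\le\infty$ of their lifespan. A radial solution of this kind is asymptotically a regular part plus at most one rescaled copy of $\pm W$, where $W=(1+|x|^2/3)^{-1/2}$ \cite{DKMrad,Shen}.

Chen, Holmer and Shen \cite{CHS} showed that without radial symmetry neither the shape nor the number of bubbles is so restricted. From one sign-changing stationary state they built a global solution whose single bubble never settles on a shape. They also built solutions with two concentric bubbles, for $T=\infty$ and for $T<\infty$. This raises three questions. Can the shape fail to converge at a finite blow-up time? Which stationary states allow it? How many bubbles can share one center? We answer the first and third, and we answer the second among nondegenerate states.

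\subsection{Main results}
A \emph{stationary state} is a nonzero $F\in\dot H^1$ with $-\Delta F=F^5$. We write
\[
 F_\lambda=\lambda^{-\frac12}F(\cdot/\lambda),\qquad
 \Lambda=\tfrac12+x\cdot\nabla,\qquad L_F=-\Delta-5F^4,\qquad r=|x|.
\]
Translations, dilations and orthogonal maps generate the \emph{similarities}. With the Kelvin transform they generate the conformal group, which preserves stationary states. Following \cite{DKMcomp}, $F$ is \emph{nondegenerate} if the kernel of $L_F$ in $\dot H^1$ is the tangent space of its conformal orbit.

A solution has a \emph{fixed-profile resolution} if there are a free wave $v_L$ and finitely many $\mathbf f_j\in\cH$ such that, for every sequence $t_n\uparrow T$,
\begin{equation}\label{FP}
 \vec u(t_n)=\vec v_L(t_n)+\sum_jS_{j,n}\mathbf f_j+o_{\cH}(1).
\end{equation}
Here the $S_{j,n}$ are similarities acting isometrically on $\cH$, and $S_{i,n}^{-1}S_{j,n}$ leaves every compact set if $i\ne j$. Conjecture~5.5 of \cite{DKM} asserts \eqref{FP} with traveling waves as profiles.

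\begin{theorem}[Oscillation at finite and infinite time]\label{th:osc}
Let $Q$ be a nondegenerate stationary state that changes sign, and let $T\le\infty$. Put $\lambda(t)=e^{-1/(T-t)}$ if $T<\infty$ and $\lambda(t)=e^{-t}$ if $T=\infty$. There are a smooth solution $u$ of \eqref{wave} on an interval $[t_0,T)$, a finite-energy free wave $v$, and a smooth path $F(t)$ in a compact subset of the conformal orbit of $Q$, such that
\begin{equation}\label{osc}
 \big\|\vec u(t)-\vec v(t)-(F(t)_{\lambda(t)},0)\big\|_{\cH}\longrightarrow0\qquad(t\uparrow T).
\end{equation}
The limit points of $F(t)$ represent a continuum of similarity classes, and $u$ has no fixed-profile resolution. If $T<\infty$, the data $\vec u(t_0)$ are smooth and compactly supported.
\end{theorem}

The change of sign is necessary, since a state of one sign is similar to $\pm W$ \cite{CGS}. No symmetry is assumed. Examples are the Hopf state \cite[Theorem~A.1]{CHS} and the single-node state of \cite[Appendix~A]{CHS3}; see also \cite{MW}. We have not removed the nondegeneracy hypothesis.

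The towers are built from the Hopf profiles $P$ and $\Qw$ of Proposition~\ref{pr:hopf}. The constants $c_j>0$ are given by \eqref{constants}.

\begin{theorem}[Global towers of every length]\label{th:global}
For every $J\ge1$ there is a smooth solution of \eqref{wave} on an interval $[t_0,\infty)$ with
\[
 \Big\|\vec u(t)-\sum_{j=1}^J(P_{\lambda_j(t)},0)\Big\|_{\cH}\longrightarrow0,
 \qquad \lambda_j(t)=c_j\,t^{1-5^{j-1}}.
\]
\end{theorem}

\begin{theorem}[Smooth blow-up with any number of concentric bubbles]\label{th:finite}
For every $J\ge1$ and $T\in\R$ there are $\vec u^{\,*}\in\cH$ and a smooth solution of \eqref{wave} on an interval $[t_0,T)$, with compactly supported data, such that as $t\uparrow T$
\[
 \Big\|\vec u(t)-\vec u^{\,*}-\Big((\Qw)_{\lambda_1(t)}+\sum_{j=2}^JP_{\lambda_j(t)},0\Big)\Big\|_{\cH}\longrightarrow0,
 \qquad \lambda_j(t)=c_j(T-t)^{1+3\cdot5^{j-1}}.
\]
\end{theorem}

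The exponents are $0,-4,-24,-124,\dots$ and $4,16,76,376,\dots$. For $J=2$ the rates and constants agree with \cite[Theorems~1.2 and~1.3]{CHS}. That paper also gives finer expansions of the two scales and a stationary exterior at blow-up, which we do not pursue. Its finite-time solution is constructed in the energy class. Theorems~\ref{th:global} and~\ref{th:finite} use its computer-assisted nondegeneracy theorem as a cited input.

\subsection{Relation to previous work}
Resolution along one sequence of times holds for all bounded solutions \cite{DJKM}. The counterexamples to \eqref{FP} in \cite{CHS5,CHS3,CHS} are global in time, and each treats one particular state. They steer the bubble by the quadratic force of radiation packets. In \cite{CHSconf}, arcs of stationary states transverse to the conformal orbits, should any exist, are realized by global solutions as well. Our mechanism is different: slowly varying radiation acts linearly on the tail of a shrinking bubble. Nonunique bubbles were known earlier for the harmonic map heat flow \cite{Topping} and for wave maps \cite{EM}, with specially designed targets.

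Two-bubble towers for wave equations go back to Jendrej \cite{J} and, in finite time, to Jendrej and Krieger \cite{JK}. For equivariant wave maps, towers of every length were constructed by Krieger and Palacios \cite{KP} in finite time and by Hwang and Kim \cite{HK} in infinite time. For \eqref{wave}, Kadar \cite{Kadar1,Kadar2} obtained any number of ground states with separated centers. Smooth Type~II blow-up with ground-state profiles is also due to him \cite{Kadar2}.

We borrow the following ideas. Alternating elliptic and wave corrections originate with Krieger, Schlag and Tataru \cite{KST}. Kadar \cite{Kadar2} runs this scheme in spaces of conormal functions, uses radiation to drive the resonance of $W$, and finishes by an energy estimate with a rapidly decaying weight. We follow that plan. From \cite{CHS} we take the harmonic-moment law for the scales, the identity behind \eqref{identity}, the coercivity argument and the terminal selection of negative modes. Inversion at a regular nodal point was used by Yuan \cite{Yuan}.

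\subsection{Outline of the proofs}
Section~\ref{s:exact} turns an approximate solution with an error of infinite order into an exact one. Section~\ref{s:iteration} reduces the construction of such approximations to three properties.

\paragraph{The oscillating core.}
Radiation lets us prescribe the monopole and dipole of the bubble. In the clock $s=-\log\lambda$, the other parameters obey a mechanical system with a proper potential, and this system is damped backward in time. It therefore has a bounded orbit while the monopole oscillates about zero. Vanishing of the monopole is invariant under similarities, so the shape cannot converge. This is Section~\ref{s:osc}.

\paragraph{The towers.}
Let $\tau$ be $t$ or $T-t$. The quadrupole interaction forces $\lambda_{j+1}/\tau\asymp(\lambda_j/\tau)^5$. In scale-invariant units the force on the $j$th bubble is then of order $(\lambda_j/\tau)^2$. Hence the single weight $(r/\tau)^2$ measures the errors at all bubbles, and one iteration treats every $J$. This is Section~\ref{s:tower}.

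\section{Stationary states and their tails}

\subsection{Monopole and dipole}
Stereographic projection identifies $\dot H^1(\R^3)$ with $H^1(\mathbb S^3)$. Stationary states and elements of $\ker L_F$ lift to smooth functions; see \cite[Section~3]{DKMcomp}. A function with a smooth lift has an expansion, which may be differentiated,
\[
 f(x)=\frac{m(f)}r+\frac{\mathbf p(f)\cdot x}{r^3}+O(r^{-3}).
\]
We put $\tail(f)=(m(f),\mathbf p(f))\in\R^4$ and $\cK_F=\ker L_F\cap\ker\tail$. A family of functions is \emph{regular} if all derivatives of its lift, in the parameters and on $\mathbb S^3$, are bounded. A regular family of stationary states must also stay in a compact subset of one orbit.

Let $\ip{\cdot}{\cdot}$ be the $L^2$ pairing. Green's formula gives
\begin{align}
 \ip{5F^4Z}{b_0+b\cdot x}&=4\pi\big(b_0m(Z)+b\cdot\mathbf p(Z)\big)&&(Z\in\ker L_F),\label{flux}\\
 \ip{(\Lambda+1)Z'}{Z}&=0&&(Z'\in\ker L_F,\ Z\in\cK_F).\label{identity}
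\end{align}
For \eqref{identity}, pair $L_F(r^2Z')=-4(\Lambda+1)Z'$ with $Z$. The boundary term at radius $R$ is $O(R^{-1})$.

\subsection{The Hopf profiles}
Let $\cS$ be the class of functions odd under both $\operatorname{diag}(1,-1,-1)$ and $\operatorname{diag}(-1,1,-1)$. The quarter-turn $x\mapsto(-x_2,x_1,x_3)$ acts on $\cS$ as an involution. From now on \emph{odd} and \emph{even} refer to it, and $f_-$ is the odd part of $f$. The only affine functions in $\cS$ are the multiples of $x_3$, which are even. Thus $f(0)=0$ and $\nabla f_-(0)=0$ for smooth $f\in\cS$.

The following is \cite[Sections~2.2, 2.3 and Theorem~A.1]{CHS}, after an overall change of sign.

\begin{proposition}[Chen--Holmer--Shen]\label{pr:hopf}
There are stationary states $P,\Qw\in\cS$, with $P$ odd, and constants $\beta,g>0$ such that
\begin{align*}
 P&=\beta x_1x_2+O(r^3),& \Qw&=g(x_3+2x_1x_2)+O(r^3)&&(r\to0),\\
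 P&=\beta x_1x_2r^{-5}+O(r^{-4}),& \Qw&=-gx_3r^{-3}+O(r^{-3})&&(r\to\infty).
\end{align*}
For $F=P$ and $F=\Qw$ one has $\ker L_F\cap\cS=\R\Lambda F$.
\end{proposition}

By Green's formula, and by differentiating $\int F_\lambda^5H$ in $\lambda$,
\begin{equation}\label{moments}
 \int P^5x_1x_2=\frac{4\pi\beta}3,\qquad \int\Qw^5x_3=-4\pi g,\qquad
 -5\int F^4\Lambda F\,H=\big(k+\tfrac12\big)\int F^5H.
\end{equation}
Here $F$ is either profile and $H$ is a homogeneous polynomial of degree $k\le2$.

\subsection{Two elliptic estimates}
\begin{lemma}\label{lem:ell}
\textup{(i)} Let $F(s)$ be a regular path of stationary states and $f(s)\perp\ker L_{F(s)}$. The solution $\phi\in\dot H^1$ of $L_F\phi=f$ that is $\dot H^1$-orthogonal to the kernel satisfies
\[
 \|\partial_s^k\phi\|_\infty\lesssim_k\sum_{i\le k}\|\langle y\rangle^{17/6}\partial_s^if\|_\infty .
\]
\textup{(ii)} Let $0<\kappa<2$, $\kappa\ne1$. Suppose $w$ is smooth, $|w|\le1$ and $|\Delta w|\le r^{\kappa-2}$ on the unit ball, and the Taylor polynomial of degree $\lfloor\kappa\rfloor$ of $w$ at $0$ vanishes. Then $|w|\lesssim_\kappa r^\kappa$.
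\end{lemma}
\begin{proof}
(i) We have $\langle y\rangle^{-17/6}\in L^{6/5}\subset\dot H^{-1}$. The operator $L_F:\dot H^1\to\dot H^{-1}$ is Fredholm and its kernel has constant dimension along an orbit. Its partial inverse is therefore smooth in $F$. This bounds $\partial_s^k\phi$ in $L^6$, and interior estimates give $L^\infty$.

(ii) Write $w$ as a Newton potential plus a bounded harmonic function. Subtract from the Newton kernel its Taylor polynomial of degree $\lfloor\kappa\rfloor$ in $x$. The regions $|y|<2r$ and $|y|>2r$ each contribute $O(r^\kappa)$.
\end{proof}

\section{The linearized wave and the exact solution}\label{s:exact}

Let $s=s(t)$ increase to $\infty$ as $t\uparrow T$. Put $\ell=dt/ds$ and $D=\ell\partial_t$. Consider cores $q_j=F_j(s)_{\lambda_j}$, $1\le j\le J$, where the $F_j$ are regular paths of stationary states. Assume
\[
 |D^k\log\ell|+|D^k\log\lambda_j|\lesssim1\quad(k=1,2),\qquad
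 \eps_j:=\lambda_j/\ell\lesssim e^{-s/2},\qquad \lambda_{j+1}/\lambda_j\to0.
\]
We work either with all functions or entirely in $\cS$. In that class choose a regular, uniformly independent basis $\hat Z_\alpha(s)$ of each $\ker L_{F_j}$. Let $\lambda_\alpha,\eps_\alpha$ be the parameters of the core to which $\alpha$ belongs, and put $Z_\alpha=(\hat Z_\alpha)_{\lambda_\alpha}$.

We assume $m(\hat Z_\alpha)=0$, so that $Z_\alpha\in L^2$, and set $\sigma_\alpha=\eps_\alpha$. If $J=1$ we allow one exceptional index $0$ with $m(\hat Z_0)=1$, and set $\sigma_0=\eps_1^{1/2}$. Write $\cR(U)=\Box U-U^5$ and $L=-\Delta-5U^4$.

\begin{proposition}\label{pr:exact}
There is $\eta_*>0$, depending only on the paths $F_j$ and the bases, with the following property. Let $U$ be smooth, with $\vec U(t)\in\cH$, and suppose that
\begin{gather}
 \|\nabla U\|_{H^k}\lesssim e^{C_ks},\qquad\|\cR(U)\|_{H^k}\lesssim_{k,N}e^{-Ns}\qquad\text{for all }k,N,\label{H1}\\
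 \|DU\|_6\lesssim1,\qquad \limsup_{t\uparrow T}\Big\|U-\sum q_j\Big\|_6\le\eta_*,\label{H2}\\
 \|D^k(LZ_\alpha)\|_{6/5}=o(\sigma_\alpha),\qquad
 D^k\ip{LZ_\alpha}{Z_\beta}=O(\eps_\alpha\eps_\beta)+o(\sigma_\alpha\sigma_\beta)\qquad(k=0,1).\label{H3}
\end{gather}
Then \eqref{wave} has a smooth solution $u$ on some $[t_0,T)$ with $\|\vec u-\vec U\|_{\cH}=O(e^{-Ns})$ for all $N$.
\end{proposition}

\begin{proof}
We first study $h_{tt}+Lh=f$ with $(h,h_t)\in H^1\times L^2$. Constants called $C_0$ depend only on the paths and the bases.

\emph{Step 1: coordinates.} Put $Y_\alpha=\partial_tZ_\alpha-\gamma_\alpha Z_\alpha$, where $\gamma_0=\lambda_1'/(2\lambda_1)$ for the exceptional index and $\gamma_\alpha=0$ otherwise. The monopole of $Y_\alpha$ vanishes, so $\|Y_\alpha\|_2+\|DY_\alpha\|_2\lesssim\eps_\alpha$. Write
\begin{gather*}
 h=h^\perp+\sum a_\alpha Z_\alpha,\qquad \ip{\nabla h^\perp}{\nabla Z_\alpha}=0,\qquad v=h_t-\sum a_\alpha Y_\alpha,\\
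 \cN_0^2=\ell^{-2}\|h\|_2^2+\sum\eps_\alpha^2a_\alpha^2,\qquad
 \cN^2=\|\nabla h^\perp\|_2^2+\|v\|_2^2+\cN_0^2 .
\end{gather*}
Then $\sigma_\alpha|a_\alpha|\lesssim\cN$. For the exceptional index, take the $L^2(r<\ell)$ norm in the decomposition of $h$ and use $\|Z_0\|_{L^2(r<\ell)}\asymp\ell\sigma_0$.

We have $h^\perp_t=v-\sum b_\alpha Z_\alpha$ with $b_\alpha=a_\alpha'+\gamma_\alpha a_\alpha$. Differentiating the orthogonality conditions gives
\[
 \sum_\beta\ip{\lambda_\beta^{-1}Z_\beta}{-\lambda_\alpha\Delta Z_\alpha}\,\lambda_\beta b_\beta=O(\cN).
\]
Both factors in the pairing are normalized in $L^2$, so the entries joining different cores tend to zero. Hence $|b_\alpha|+|a_\alpha'|\lesssim\cN/\lambda_\alpha$. It follows that
\begin{equation}\label{veq}
 v_t=-Lh+f+O_{L^2}(\cN/\ell),\qquad |D\cN_0^2|\lesssim\cN^2 .
\end{equation}

\emph{Step 2: energy.} Let $E=\|v\|_2^2+\ip{Lh}h$. Expand the second term in $h^\perp$ and $a_\alpha$, and use $h^\perp_t+\sum a_\alpha'Z_\alpha=v-\sum\gamma_\alpha a_\alpha Z_\alpha$. With summation over repeated indices,
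\begin{align*}
 E'={}&2\ip{v_t+Lh}v-2\gamma_\alpha a_\alpha\ip{h}{LZ_\alpha}-5\ip{(U^4)_th^\perp}{h^\perp}\\
 &+2a_\alpha\ip{(LZ_\alpha)_t}{h^\perp}+a_\alpha a_\beta\ip{LZ_\alpha}{Z_\beta}_t .
\end{align*}
By \eqref{H2}--\eqref{veq},
\begin{equation}\label{energy}
 |DE|\lesssim\cN^2+\cN\ell\|f\|_2 .
\end{equation}

Let $\Pi_j$ be the projection on the negative spectrum of $L_{q_j}$, and $N_j=(-L_{q_j}\Pi_j)^{1/2}$. The rank of $\Pi_j$ is finite and constant along a conformal orbit. So after rescaling, $\Pi_j$ and $N_j$ depend smoothly on $F_j$ and have exponentially decaying range. In particular $\lambda_jN_j\ge C_0^{-1}$ on this range. The maps $N_j:\dot H^1\to L^2$ and $\lambda_j\Pi_j:\dot H^{-1}\to L^2$ are uniformly bounded. We claim that for late times
\begin{equation}\label{coercive}
 \cN^2\le C_0E+C_0^2\sum\|N_jh^\perp\|_2^2+C\cN_0^2 .
\end{equation}

By \eqref{H2} and \eqref{H3} it suffices to bound $\|\nabla h^\perp\|_2^2$ by multiples of the form of $-\Delta-5\sum q_j^4$ and of $\sum\|N_jh^\perp\|_2^2$. If this fails, there is a sequence with $\|\nabla h^\perp_n\|_2=1$ and $N_jh^\perp_n\to0$ on which the form has a nonpositive limit. Pass to a subsequence on which the $F_j$ converge and $h^\perp_n$ has a weak limit $\phi_j$ in the frame of each core. The limit of the form is
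\[
 \Big(1-\sum\|\nabla\phi_j\|_2^2\Big)+\sum\ip{L_{F_j}\phi_j}{\phi_j}.
\]
The first term is nonnegative because the frames are orthogonal. The others are nonnegative because $\phi_j$ is orthogonal to the negative modes. All terms thus vanish. Then $\phi_j$ lies in the kernel and is orthogonal to it, so $\phi_j=0$, and the first term equals one. This contradiction proves \eqref{coercive}.

\emph{Step 3: negative modes.} Put $z_j^\pm=\Pi_jv\pm N_jh^\perp$. Then
\begin{equation}\label{modes}
 \lambda_j\|\partial_tz_j^\pm\mp N_jz_j^\pm\|_2\le(C_0\eta_*+o(1))\cN+\lambda_j\|f\|_2 .
\end{equation}
Indeed, the derivatives of $\Pi_j,N_j$ and the error in \eqref{veq} contribute $O(\eps_j\cN)$. The term $5\lambda_j\Pi_j[(U^4-q_j^4)h^\perp]$ is controlled by \eqref{H2} and the separation of scales. The term $a_\alpha\lambda_j\Pi_jLZ_\alpha$ is $o(\cN)$ by \eqref{H3}. There remains $\lambda_jb_\alpha N_jZ_\alpha$, which is zero if $\alpha$ belongs to core $j$. Otherwise it is $o(\cN)$, since $Z_\alpha/\lambda_\alpha$ tends weakly to zero in $L^2$ in the frame of that core.

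\emph{Step 4: the linear inverse.} By \eqref{H1} we can choose $\theta(s)$ with $\theta'\to\infty$, $\theta'\le s$ and $\ell\|\cR(U)\|_{H^1}\le e^{-2\theta}$ for large $s$. On $[t_0,t_1]$ impose
\[
 z_j^-(t_0)=0,\qquad (h,h_t)(t_1)=\sum(\psi_j,-N_j\psi_j)\quad\text{for some }\psi_j\in\operatorname{ran}\Pi_j(t_1).
\]
At $t_1$, the separation of scales gives $\|z_j^+\|_2+\cN_0=o(\cN)$, $\cN\le C_0\sum\|z_j^-\|_2$ and $|E|\le C_0\cN^2$.

Let $A=\sup e^\theta\cN$ and $A_f=\sup e^\theta\ell\|f\|_2$. Integrate \eqref{modes} from $t_0$ for $z^-$ and from $t_1$ for $z^+$. Since $\eps_j\theta'\to0$, we get $e^\theta\|z_j^\pm\|_2\le(C_0\eta_*+o(1))(A+A_f)$, where $o(1)$ now refers to $t_0\uparrow T$. Next integrate $DE$ and $D\cN_0^2$ from $t_1$, using $\int_s^\infty e^{-2\theta}=o(e^{-2\theta(s)})$. By \eqref{coercive},
\[
 A^2\le(C_0\eta_*^2+o(1))(A+A_f)^2 .
\]
Thus $A\le A_f$ if $\eta_*$ is small and $t_0$ is late.

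In particular, for $f=0$ the linear map $(\psi_j)\mapsto(z_j^-(t_0))$ is injective. It is therefore bijective, and the boundary problem is solvable for each $f$. A weak limit as $t_1\uparrow T$ is a solution on $[t_0,T)$ with $z^-(t_0)=0$ and $A\le A_f$. The same estimate, without terminal terms, shows that it is the only one with $A<\infty$. So it depends linearly on $f$.

\emph{Step 5: the nonlinear equation.} If $\ell\|f\|_{H^1}\le e^{-\theta}$, Step~4 gives $\|h\|_{H^1}+\|h_t\|_2\lesssim e^{Cs-\theta}$. The free Duhamel formula from time $T$, applied to $\Box h=5U^4h+f$, improves this to $\|h\|_{H^2}\lesssim e^{C's-\theta}$. Take
\[
 f=-\cR(U)+(U+h)^5-U^5-5U^4h .
\]
Since $H^2$ is an algebra and $\theta(s)/s\to\infty$, we obtain a contraction of the ball $\sup e^{3\theta/4}\|h\|_{H^2}\le1$ for late $t_0$. Repeating the Duhamel argument, with one derivative gained each time, gives $\|h\|_{H^k}=O(e^{-Ns})$ for all $k,N$. Hence $u=U+h$ is smooth.
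\end{proof}

\begin{remark}\label{rem:support}
If $T<\infty$, multiply $\vec u(t_0)$ by a cutoff equal to one on $r<R$ and to zero on $r>2R$. For large $R$ the new data have small energy on $r>R/2$. By small-data theory and finite propagation speed, the new solution is smooth on $[t_0,T)$ and equals $u$ near $r=0$. Its difference from $u$ converges in $\cH$ as $t\uparrow T$. So compact support can always be arranged at the end.
\end{remark}

\section{Approximation to all orders}\label{s:iteration}

Fix $\delta=\frac16$. Let $\chi=\chi_0(r/\ell)$, where $\chi_0$ is smooth, equals one on $[0,\frac12]$ and vanishes on $[1,\infty)$. The \emph{tube} is the region $r\le2\ell$. Each construction comes with weights $\vr,\hat\ell,d$ such that, in the tube,
\[
 \vr\asymp e^{-s},\qquad\hat\ell\asymp\ell,\qquad d\asymp r+\lambda_J .
\]
We write $f\in\cO(\omega)$ if, in a region where $\vr$ is small,
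\begin{equation}\label{O}
 |\partial_t^k\nabla^nf|\le C_{k,n,\eta}\,\vr^{-\eta}\,\hat\ell^{-k}d^{-n}\omega\qquad\text{for all }k,n\ge0,\ \eta>0 .
\end{equation}
For functions of $s$ alone the weights are evaluated at $r=0$. These bounds multiply. They are unchanged in the tube if time derivatives are taken at fixed $x/\lambda_j$. If $\Box f$ or $L_{q_j}f$ lies in $\cO(d^{-2}\omega)$, it suffices to check \eqref{O} for $n=0$, by interior elliptic estimates on balls of radius $d/2$.

We shall define decreasing families of linear spaces $\cW^a$ of corrections and $\cF^a$ of sources, $a\ge0$. The cores depend on a path $\zeta(s)\in\R^n$ with $\zeta\in\cO(\vr^\delta)$. The approximate solution $U$ depends on $\zeta$ and on $w\in\cW^0$. Its residual has the form
\begin{equation}\label{split}
 \cR(U)=f_\zeta+\cL_\zeta w+\mathfrak n(\zeta,w),\qquad \cL_\zeta=\Box-5\sum(\chi q_j)^4 .
\end{equation}
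A linear map $\Phi_\zeta:\cF^a\to\cO(\vr^a)$ records the normalized pairings with the zero modes.

A bound holds \emph{with differences} if changing $(\zeta,w)$ by an element of $\cO(\vr^a)\times\cW^a$ changes the quantity by a term whose order is higher by $a$. The bounds below are products of bounds on individual factors, and the increment of each factor gains $\vr^a$. So they hold with differences automatically. We need three properties.

\begin{itemize}
\item[(A)] $f_\zeta+\cL_\zeta w\in\cF^0$ and $\mathfrak n\in\cF^\delta$, with differences.
\item[(B)] $\Phi_\zeta\cR(U)-\cG(\zeta)\in\cO(\vr^\delta)$, with differences. Here $\cG(\zeta)$ is a smooth function of $(s,\zeta,\dot\zeta,\ddot\zeta)$ with bounded derivatives near $\zeta=0$, and $\cG(0)=0$. Its linearization $\cG'(0)$ maps $\cO(\vr^a)$ onto itself for each $a\ge\delta$.
\item[(C)] If $f\in\cF^a$ and $\Phi_\zeta f\in\cO(\vr^{a+\delta})$, then $\cL_\zeta w-f\in\cF^{a+\delta}$ for some $w\in\cW^a$.
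\end{itemize}

\begin{lemma}\label{lem:iteration}
Under \textup{(A)--(C)} there are $\zeta\in\cO(\vr^\delta)$ and $w\in\cW^0$ with $\cR(U)\in\cF^a$ for all $a$.
\end{lemma}
\begin{proof}
Suppose $\cR(U)\in\cF^a$ and $\Phi_\zeta\cR(U)\in\cO(\vr^{a+\delta})$. This holds for $a=0$ at $(\zeta,w)=0$. By (C) and (A), a change of $w$ in $\cW^a$ brings the residual into $\cF^{a+\delta}$. Its image $e$ under $\Phi_\zeta$ lies in $\cO(\vr^{a+\delta})$.

Add to $\zeta$ a solution $\zeta'\in\cO(\vr^{a+\delta})$ of $\cG'(0)\zeta'=-e$. By (A) the residual stays in $\cF^{a+\delta}$. Since $\cG(\zeta+\zeta')-\cG(\zeta)+e\in\cO(\vr^{a+2\delta})$, property (B) puts the new pairings in $\cO(\vr^{a+2\delta})$. This is the hypothesis with $a+\delta$ in place of $a$.

Sum the increments asymptotically, as in Borel's lemma, with cutoffs to smaller and smaller values of $\vr$. The sum differs from late iterates by terms of arbitrarily high order. By (A), its residual lies in every $\cF^a$.
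\end{proof}

\section{The oscillating core}\label{s:osc}

Let $\cM$ be the conformal orbit of $Q$. If $T<\infty$, put $s=(T-t)^{-1}$, $\ell=s^{-2}$ and $\gamma=2/s$. If $T=\infty$, put $s=t$, $\ell=1$ and $\gamma=0$. In both cases $\lambda=e^{-s}$ and $\eps=\lambda/\ell$. Dots denote $s$-derivatives.

\subsection{The reduced equation}
Let $q=F(s)_\lambda$ with $F(s)\in\cM$, and let $Z\in\cK_F$. Applying \eqref{identity} to $\dot F$ and $\Lambda F$, we obtain
\begin{equation}\label{reduced}
 \eps^{-2}\ip{q_{tt}}{Z_\lambda}
 =\ip{(\partial_s+\Lambda+\gamma)(\partial_s+\Lambda)F}Z
 =\ip{\ddot F-(2-\gamma)\dot F-(1-\gamma)\Lambda F}Z .
\end{equation}

\begin{proposition}\label{pr:ode}
There are $m_0>0$ and a regular family $F(s,\zeta)\in\cM$, defined for large $s$ and small $\zeta\in\R^n$, such that:
\begin{enumerate}
\item $\tail(F)=(m_0\sin s,e_3)$, and $\tail|_{\cM}$ is a submersion on the closure of the family;
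\item the $\partial_{\zeta_\alpha}F$ form a uniformly independent basis of $\cK_F$;
\item inserting $F(s,\zeta(s))$ and $Z=\partial_{\zeta_\alpha}F$ in \eqref{reduced} gives an operator $\cG$ with the properties listed in \textup{(B)}.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{The constraint manifold.} Let $\cM_0=\{F\in\cM:\tail(F)=(0,e_3)\}$. Some ball in $\{Q>0\}$ touches the nodal set, and there $\nabla Q\ne0$ by Hopf's lemma. Inversion at that point, a rotation and a dilation produce an element of $\cM_0$. At any point of $\cM_0$, rotations and dilation vary the dipole freely, and translating the Kelvin transform varies the monopole. So $\tail$ is a submersion there. By nondegeneracy $T_F\cM_0=\cK_F$. We give $\cM_0$ the $L^2$ metric.

\emph{The potential.} On $\cM_0$ put $\cP(F)=\frac12\|\Lambda F\|_2^2$. The adjoint of $\Lambda$ is $-\Lambda-2$, so \eqref{identity} gives
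\[
 d\cP(Z)=\ip{\Lambda F}{\Lambda Z}=-\ip{(\Lambda+2)\Lambda F}Z=-\ip{\Lambda F}Z .
\]
For $\gamma=0$ and a path in $\cM_0$, the vanishing of \eqref{reduced} therefore reads
\begin{equation}\label{mech}
 \nabla_s\dot F-2\dot F+\operatorname{grad}\cP=0 .
\end{equation}
The function $H=\frac12\|\dot F\|_2^2+\cP(F)$ satisfies $\dot H=2\|\dot F\|_2^2$.

The sublevel sets of $\cP$ are compact. Indeed, every conformal map is an isometry of $\mathbb S^3$ followed by a dilation and a translation. So $F\in\cM_0$ has the form $G_\mu(\cdot-c)$, with $G$ in the compact set $\{G\in O(4)Q:m(G)=0\}$ and $\mu^{3/2}\mathbf p(G)=e_3$. Hence $\mu\gtrsim1$. The functions $\Lambda G,\partial_1G,\partial_2G,\partial_3G$ are independent, because no nonzero $L^6$ function is invariant under a one-parameter group of translations or dilations. By compactness,
\[
 \|\Lambda F\|_2=\|\mu\Lambda G+c\cdot\nabla G\|_2\gtrsim\mu+|c| .
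\]
This proves the claim. The set $\Sigma$ of minimizers of $\cP$ is nonempty and compact.

\emph{A trapped orbit.} At a rest point in $\Sigma$, the linearization of \eqref{mech} is $\ddot\zeta-2\dot\zeta+\operatorname{Hess}\cP\,\zeta=0$ with $\operatorname{Hess}\cP\ge0$. Its energy does not increase backward in time. Its backward propagator over a time $S$ thus has norm $O(1+S)$, uniformly on $\Sigma$. Fix $S$ so that this norm is at most $\frac14e^{\delta S/2}$.

By Sard's theorem choose a regular value $c_*>\min\cP$ close to the minimum. Then $\mathcal B=\{H\le c_*\}$ is a small compact neighborhood of $\Sigma\times\{0\}$ in $T\cM_0$. On $\mathcal B$ the differential of the backward time-$S$ map has norm at most $\frac12e^{\delta S/2}$. There is no rest point with $H=c_*$, so this map sends $\mathcal B$ into $\{H<c_*\}$.

Near the compact set $\{\cP\le c_*\}$, trivialize the submersion by maps $\Psi(\cdot,m)$ from $\cM_0$ to $\{\tail=(m,e_3)\}$, with $\Psi(\cdot,0)$ the identity. For $F=\Psi(p(s),m_0\sin s)$, the vanishing of \eqref{reduced} is a second-order equation for $p$. It is a $C^1$-small perturbation of \eqref{mech}, uniformly in $s\ge s_0$, if $m_0$ and $1/s_0$ are small. So its backward time-$S$ maps send $\mathcal B$ into itself, with differentials bounded by $e^{\delta S/2}$.

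Solve backward from $\mathcal B$ at the times $s_0+kS$, and pass to a subsequential limit as $k\to\infty$. This gives a precompact solution $p$ on $[s_0,\infty)$. The equation bounds all its derivatives. With a parallel orthonormal frame $E_\alpha$ along $p$, set
\[
 F(s,\zeta)=\Psi\Big(\exp_{p(s)}\sum\zeta_\alpha E_\alpha(s),\,m_0\sin s\Big).
\]
Then (1), (2) and $\cG(0)=0$ hold. The equation $\cG'(0)\zeta=0$ is the variational equation along $p$. Its propagator from $s'$ back to $s$ is $O(e^{\delta(s'-s)/2})$. For $a\ge\delta$, integration from infinity inverts $\cG'(0)$ on $\cO(\lambda^a)$.
\end{proof}

From now on $q=F(s,\zeta(s))_\lambda$. Thus $q\in\cO(\lambda^{1/2}d^{-1})$ in the tube, with $\vr=\lambda$, $\hat\ell=\ell$ and $d=r+\lambda$. Powers of $\ell$ are absorbed by $\vr^{-\eta}$.

\subsection{The radiation}
Let $\tau=T-t$ or $\tau=-t$, so that $\lambda=e^{-1/\tau}$ or $\lambda=e^\tau$ increases with $\tau$. If $T<\infty$, we extend $\lambda$, $\chi$ and the data $f,\psi$ below by zero to $\tau\le0$. For $\psi=(\psi_0,\psi_1)$ with values in $\R\times\R^3$, define
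\[
 \cE f(\tau,x)=\int\frac{f(\tau-|x-y|,y)}{4\pi|x-y|}\,dy,\qquad
 \cV\psi(\tau,x)=\frac1{4\pi}\int_{\mathbb S^2}(\psi_0+\vartheta\cdot\psi_1)(\tau+\vartheta\cdot x)\,d\vartheta .
\]
Then $\Box\cE f=f$, and $\cV\psi$ is a free wave with value $\psi_0$ and gradient $\psi_1'/3$ on the axis $r=0$.

Put $\omega=\lambda^{1/3}d^{7/6}$. Let $\cF^a$ consist of the functions in $\cO(\lambda^ad^{-2}\omega)$ supported in $r\le\ell$. Let $\cW^a$ consist of the functions
\[
 w=\cE f+\cV\psi,\qquad f\in\cF^a,\quad\psi\in\cO(\lambda^{a+1/3}),
\]
that lie in $\cO(\lambda^a\omega)$ in the tube.

Cutoffs in time are always applied to $f$ and $\psi$ rather than to $w$. In the summation of Lemma~\ref{lem:iteration} this costs at most $7/6$ orders in each term, since $d\ge\lambda$, and that is harmless. We cut $f$ and $\psi$ off to the times where $\lambda$ is small. This does not change $w$ where $\lambda(\tau+r)$ is small, and it gives $\cV\psi$ finite energy.

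Let $\lambda_+=\min(1,\lambda(\tau+r))$, which is comparable to $\lambda$ in the tube. For $w\in\cW^a$ and spacetime derivatives of any order $k$,
\begin{equation}\label{ext}
 |\partial^kw|\lesssim_{k,\eta}\lambda_+^{a+1/3-\eta}\langle r\rangle^{-1}\qquad\text{on }\operatorname{supp}(1-\chi).
\end{equation}
For $\cV\psi$, use that $\vartheta\cdot x$ is uniformly distributed on $[-r,r]$. For $\cE f$, split $f$ smoothly at $|y|\approx\ell/4$. On the inner part differentiate the kernel and the time argument, and on the outer part differentiate $f$. The cutoff makes $\sup\langle r\rangle|w|$ on $\operatorname{supp}(1-\chi)$ as small as we wish.

We solve the equation outside the tube exactly. Since $\tau-|x-y|+|y|\le\tau+|x|$,
\[
 |f|\le\lambda_+^b\langle r\rangle^{-5}\quad\Longrightarrow\quad|\cE f|\le C\lambda_+^b\langle r\rangle^{-1},
\]
with $C$ independent of $b\ge0$. By contraction, the equation $z=\cE[(1-\chi)(w+z)^5]$ has a unique small solution. The operator $\cE$ commutes with derivatives. The derivatives and differences of $z$ therefore solve linear equations with a small potential of the same kind. For $w\in\cW^0$ we get, with differences,
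\begin{equation}\label{z}
 |\partial^kz|\lesssim_{k,\eta}\lambda_+^{5/3-\eta}\langle r\rangle^{-1}.
\end{equation}
In the tube $z\in\cO(\lambda^\delta\omega)$, because $\omega\ge\lambda^{3/2}$. We set
\[
 U=\chi q+w+z,\qquad f_\zeta=\cR(\chi q),\qquad
 \Phi_\zeta f=\big(\eps^{-2}\ip f{\chi(\partial_{\zeta_\alpha}F)_\lambda}\big)_\alpha .
\]

\subsection{The three properties}
\emph{Property} (A). Up to a term in $\cO(\lambda^{1/2})$ supported in $r\asymp\ell$, we have $f_\zeta=\chi q_{tt}\in\cO(\lambda^{1/2}d^{-1})$. So $f_\zeta\in\cF^0$. Also $\cL_\zeta w\in\cF^0$, since $q^4\in\cO(d^{-2})$. The remainder
\[
 \mathfrak n=(1-\chi)(w+z)^5-\big[U^5-(\chi q)^5-5(\chi q)^4w\big]
\]
vanishes for $r\ge\ell$. Its terms are bounded by those of the types $q^4z$, $q^3\omega^2$ and $\omega^5$. These lie in $\cF^{1/6}$, $\cF^{11/6}$ and $\cF^{4/3}$.

\emph{Property} (B). Let $\Xi$ be the rescaling by $\lambda$ of a regular family with $\tail=0$, so that $\Xi\in\cO(\lambda^{5/2}d^{-3})$. Since $\int d^{-23/6}dx\asymp\lambda^{-5/6}$, we have $\ip f{\chi\Xi}\in\cO(\lambda^{a+2})$ for $f\in\cF^a$. For $w\in\cW^a$, integration by parts gives
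\begin{equation}\label{parts}
 \ip{\Box w}{\chi\Xi}=\ip{\chi w}{-\Delta\Xi}+\cO(\lambda^{a+17/6}).
\end{equation}
The error comes from $w_{tt}$ and from the region $r\asymp\ell$. By \eqref{split} and (A),
\begin{equation}\label{force}
 \ip{\cR(U)}{\chi\Xi}=\ip{q_{tt}}\Xi+\ip{\chi w}{L_q\Xi}+\cO(\lambda^{2+\delta}).
\end{equation}
Taking $\Xi=(\partial_{\zeta_\alpha}F)_\lambda$ and using Proposition~\ref{pr:ode} proves (B).

\emph{Property} (C). Let $f\in\cF^a$. Since $r^{-5/6-2}$ is locally integrable, the value and gradient of $\cE f$ on the axis lie in $\cO(\lambda^{a+1/3})$. Choose $\psi\in\cO(\lambda^{a+1/3})$ so that $w_0=\cE f-\cV\psi$ vanishes on the axis together with its gradient. In the tube,
\[
 |\partial_t^kw_0|\lesssim\lambda^{a+1/3-\eta},\qquad
 |\Delta\partial_t^kw_0|=|\partial_t^{k+2}w_0-\partial_t^kf|\lesssim\lambda^{a+1/3-\eta}r^{-5/6}.
\]
Lemma~\ref{lem:ell}(ii) with $\kappa=7/6$ shows that $w_0\in\cW^a$.

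It remains to remove the source $5\chi q^4w_0$. By \eqref{parts} and the hypothesis on $\Phi_\zeta f$, its pairings with $(\partial_{\zeta_\alpha}F)_\lambda$ lie in $\cO(\lambda^{a+2+\delta})$. Subtract $\sum k_\alpha q^4(\partial_{\zeta_\alpha}F)_\lambda$, with $k_\alpha$ of this order, to make them zero. Write the result as $\lambda^{-5/2}\hat f(x/\lambda)$. Then $\hat f\perp\cK_F$, and $\hat f$ and its $s$-derivatives are $O(\lambda^{a+2-\eta}\langle y\rangle^{-17/6})$.

By \eqref{flux} there is an affine function $b$, with coefficients in $\cO(\lambda^{a+2})$, such that $\hat f+5F^4b\perp\ker L_F$. Solve $L_F\phi_0=\hat f+5F^4b$ by Lemma~\ref{lem:ell}(i). Then $L_F(\phi_0+b)=\hat f$, and $\phi=(\phi_0+b)_\lambda$ lies in $\cO(\lambda^{a+1/2}d)\subset\cO(\lambda^a\omega)$. Hence $\chi\phi=\cE\Box(\chi\phi)\in\cW^a$.

The difference $\cL_\zeta(w_0+\chi\phi)-f$ consists of the terms with $k_\alpha$, the term $\chi\phi_{tt}$, and terms supported in $r\asymp\ell$. The first lie in $\cF^{a+\delta}$. The others lie in $\cO(\lambda^{a+1/2})$, hence also in $\cF^{a+\delta}$. This proves (C).

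\subsection{The exact solution and its limits}
\begin{proof}[Proof of Theorem~\ref{th:osc}]
Take $(\zeta,w)$ from Lemma~\ref{lem:iteration}, with $w=\cE f+\cV\psi$. The sources $f$ and $(1-\chi)(w+z)^5$ are integrable in time with values in $L^2$, and so are their time derivatives. Hence $\cE f+z$ has a limit in $\cH$ as $t\uparrow T$, and the limit is zero if $T=\infty$. Moreover $\|(\chi q)_t\|_2+\|\nabla((1-\chi)q)\|_2\lesssim\eps^{1/2}$. So $U$ satisfies \eqref{osc} for a suitable free wave. It satisfies \eqref{H1} by elliptic regularity and because the residual is supported in the tube. It satisfies \eqref{H2} by \eqref{ext}, \eqref{z} and the choice of the cutoff.

For \eqref{H3}, complete the $\partial_{\zeta_\alpha}F$ to a basis of $\ker L_F$ by four vector fields on $\cM$ dual to $\tail$. Exactly one of them has a monopole. We have $LZ_\alpha=-5(U^4-q^4)Z_\alpha$, and all bounds below persist after one application of $D$.

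For fixed $K\ge\frac12$, $\|Z_\alpha\|_{L^6(r>K\ell)}\lesssim K^{-1/2}\sigma_\alpha$. Also $U$ and $q$ tend to zero in $L^6(\ell/2<r<K\ell)$. By H\"older's inequality the region $r>\ell/2$ contributes $o(\sigma_\alpha)$ and $o(\sigma_\alpha\sigma_\beta)$ to \eqref{H3}.

On $r<\ell/2$ we have $Z_\alpha\in\cO(\lambda^{1/2}d^{-1})$, and $U^4-q^4-4q^3w$ is bounded by terms of the types $q^3z$, $q^2\omega^2$ and $\omega^4$. This gives $\|LZ_\alpha\|_{L^{6/5}(r<\ell/2)}\lesssim\lambda^{11/6-\eta}=o(\eps)$. These three types contribute $O(\lambda^{13/6-\eta})$ to $\ip{LZ_\alpha}{Z_\beta}$.

The remaining term is $-20\int\chi q^3wZ_\alpha Z_\beta$. Here no loss $\lambda^{-\eta}$ is allowed, so we use the equation. Differentiating the stationary equation twice along $\cM$ gives a regular family $\hat\Xi$ with $L_F\hat\Xi=20F^3\hat Z_\alpha\hat Z_\beta$. Subtracting a kernel element, we arrange $\tail(\hat\Xi)=0$. The left side of \eqref{force} now vanishes to infinite order. With $\Xi=\hat\Xi_\lambda$ we get
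\[
 20\int\chi q^3wZ_\alpha Z_\beta=-\ip{q_{tt}}\Xi+\cO(\lambda^{2+\delta})=O(\eps^2).
\]
This proves \eqref{H3}. Proposition~\ref{pr:exact} and Remark~\ref{rem:support} give $u$ and \eqref{osc}.

The limit set of $F(t)$ is compact and connected. The function $|m(F)|\,\|F\|_\infty$ is continuous on $\cM$ and invariant under similarities. Since $m(F)=m_0\sin s$, it takes both zero and positive values on the limit set. It thus takes an interval of values, and a continuum of classes occurs.

Finally, suppose \eqref{FP} holds, and let $F(t_n)\to F_*$. Rescale \eqref{FP} and \eqref{osc} by $\lambda(t_n)$ and take weak limits. Both free waves disappear, since $\lambda(t_n)\to0$ and a fixed free wave has little energy at high frequencies. Along a subsequence, at most one rescaled frame converges, and the other profiles tend weakly to zero. So $(F_*,0)$ is similar to some $\mathbf f_j$. A finite list cannot contain a continuum of classes.
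\end{proof}

\section{Towers of every length}\label{s:tower}

\subsection{Scales and weights}
We treat both theorems at once, in the class $\cS$, with the following choices.
\[
\begin{array}{l|cccc}
 &\tau&\nu&F_1&B\\ \hline
 \text{Theorem~\ref{th:global}}&t&-1&P&0\\
 \text{Theorem~\ref{th:finite}}&T-t&3&\Qw&-gx_3
\end{array}
\]
Let $F_j=P$ for $j\ge2$, $s=-\nu\log\tau$, $\ell=\tau/|\nu|$, $k_j=1+5^{j-1}\nu$ and $M_j=\|\Lambda F_j\|_2^2$. Put $\kappa_1=0$ in the global case and $\kappa_1=6\pi g^2/M_1$ in the finite case. For $j\ge2$ put $\kappa_j=10\pi\beta\,\partial_1\partial_2F_{j-1}(0)/(3M_j)>0$. The scale equations will be
\begin{equation}\label{scales}
 \lambda_1\lambda_1''-\kappa_1\lambda_1^{3/2}=0,\qquad
 \lambda_j\lambda_j''-\kappa_j(\lambda_j/\lambda_{j-1})^{5/2}=0\quad(j\ge2).
\end{equation}
They are solved by $\lambda_j=c_j\tau^{k_j}$, where
\begin{equation}\label{constants}
 c_1=\begin{cases}1,&T=\infty,\\(\kappa_1/12)^2,&T<\infty,\end{cases}\qquad
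 c_j=\Big(\frac{k_j(k_j-1)}{\kappa_j}\Big)^2c_{j-1}^5 .
\end{equation}
During the construction we take
\[
 \lambda_j=c_j\tau^{k_j}e^{\zeta_j},\qquad q_j=(F_j)_{\lambda_j},\qquad Z_j=(\Lambda F_j)_{\lambda_j},\qquad U=B+\chi\sum q_j+w .
\]
We let $f_\zeta$ be the residual at $w=0$.

On the half-space $\tau\ge0$ define
\begin{gather*}
 \hat\ell=\tau+r,\qquad\vr=\hat\ell^{\,\nu},\qquad\vr_j=\vr^{5^{j-1}},\qquad d=r+\hat\ell\vr_J,\qquad\xi=d/\hat\ell,\\
 \mu_j=\min(\xi/\vr_j,\vr_j/\xi),\qquad \Omega=\vr\xi,\qquad\Omega_-=\xi\min(\vr,\xi).
\end{gather*}
The $j$th core sits at $\xi\asymp\vr_j\asymp\eps_j$. We will use
\begin{equation}\label{elem}
 \mu_1\Omega\le\Omega_-,\qquad\Omega^2\lesssim\vr\,\Omega_-,\qquad \mu_i\mu_j\le\vr_j/\vr_i\le\vr^4\quad(i<j).
\end{equation}

A product of $k$ fields has \emph{size} $\omega$ if it lies in $\cO(d^{-k/2}\omega)$. Sources count as $k=5$. Let $\cW^a$ and $\cF^a$ be the fields and the sources in $\cS$ that have size $\vr^a\Omega$ and whose odd parts have size $\vr^a\Omega_-$. Put $\Phi_\zeta f=(\vr_j^{-2}\ip f{\chi Z_j})_j$.

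By Proposition~\ref{pr:hopf}, each $(\Lambda^kF_j)_{\lambda_j}$ has size $\mu_j^{3/2}$ in the tube. For $j\ge2$ it is odd and has size $\mu_j^{5/2}$. For $j=1$ its odd part has size $\mu_1^{5/2}$ where $\xi\le\vr$.

\subsection{The residual and the forces}
Let $A_j$ be the zone $\vr_j^3\le\xi\le\vr_j^{3/5}$, with the upper bound omitted for $j=1$. These zones cover all values of $\xi$.

\begin{lemma}\label{lem:zone}
Let $w\in\cW^0$. In $A_j$ we have $\Omega\lesssim\mu_j$. There each term of $v_j=U-\chi q_j$ has size $\Omega\mu_j^{-1/2}$, and its odd part has size $\Omega_-\mu_j^{-1/2}$. Except for the term $w$, these bounds hold with $\eta=0$ in \eqref{O}.
\end{lemma}
\begin{proof}
In $A_j$, $\mu_j\ge\xi^{2/3}$ if $\xi\le\vr$, and $\mu_1=\vr/\xi$ if $\xi\ge\vr$. Hence $\Omega\lesssim\mu_j$. The claim for $w$ is immediate. The field $B$ is even and has size $\Omega(\xi/\vr)^{1/2}$. For the larger cores $i<j$ we use
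\[
 \mu_1^{3/2}=\Omega\,(\xi/\vr_2)^{1/2},\qquad\mu_i^{5/2}=\Omega_-(\xi/\vr_{i+1})^{1/2}.
\]
For the smaller cores $i>j$, the bound $\xi\ge\vr_j^3$ gives
\[
 \mu_i^{5/2}\le(\vr_j^5/\xi)^{5/2}\le\xi^2(\vr_j/\xi)^{1/2}\le\Omega_-\mu_j^{-1/2}.\qedhere
\]
\end{proof}

\emph{Property} (A). In the expansions of $(\chi q_j+v_j)^4$ and $(\chi q_j+v_j)^5$ on $A_j$, every term with at least two factors from $v_j$ has size $\Omega^2$, by Lemma~\ref{lem:zone}. It follows that
\begin{equation}\label{potential}
 U^4-\sum(\chi q_i)^4\quad\text{has size}\quad\mu_j^4\Omega+\Omega^2\lesssim\vr\min(\vr,\xi).
\end{equation}
Applying this with $w$ replaced by $\vartheta w$, $0\le\vartheta\le1$, and integrating in $\vartheta$ gives $\mathfrak n\in\cF^2$. Likewise, on $A_j$ and with $w=0$,
\begin{equation}\label{fzeta}
 f_\zeta=\sum_i\cR(\chi q_i)-5(\chi q_j)^4v_j+(\text{size }\vr\,\Omega_-).
\end{equation}
The source $\cR(\chi q_i)$ has size $\xi^2\mu_i^{3/2}\lesssim\Omega_-\mu_i^{1/2}$. Multiplication by $q_j^4$ preserves parity for $j\ge2$, and for $j=1$ we use $\mu_1\Omega\le\Omega_-$. So $f_\zeta$ and $\cL_\zeta w$ lie in $\cF^0$. For $f_\zeta$ the bounds hold with $\eta=0$.

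\emph{Property} (B). Let $\Xi=(\Lambda^kF_j)_{\lambda_j}$ and $f\in\cF^a$. If $j\ge2$, only $f_-$ contributes to $\ip f{\chi\Xi}$. In all cases the contributing integrand lies in
\begin{equation}\label{density}
 \cO\big(\vr^a\vr_j^2\,\mu_j^{1/2}d^{-3}\big).
\end{equation}
Hence $\Phi_\zeta$ maps $\cF^a$ to $\cO(\vr^a)$. Outside $A_j\cap\{r<\ell/2\}$ we have $\mu_j\lesssim\vr$, so that region gains a factor $\vr^{1/2}$. For $w\in\cW^a$, the term $w_{tt}$ gains $\xi^2\mu_j^{1/2}\lesssim\vr^{1/2}$. The terms $q_i^4w$, $i\ne j$, gain $\mu_i\mu_j^{1/2}\le\vr^2$. Integrating by parts, we get
\begin{equation}\label{parts2}
 \begin{aligned}
 \ip{\Box w}{\chi\Xi}&=\ip{\chi w}{-\Delta\Xi}+\cO(\vr^{a+\delta}\vr_j^2),\\
 \ip{\cR(U)}{\chi\Xi}&=\ip{f_\zeta}{\chi\Xi}+\ip{\chi w}{L_{q_j}\Xi}+\cO(\vr^\delta\vr_j^2).
 \end{aligned}
\end{equation}

Now take $\Xi=Z_j$ and use \eqref{fzeta}. The terms $\cR(\chi q_i)$, $i\ne j$, gain $(\mu_i\mu_j)^{1/2}\le\vr^2$. The term $i=j$ gives $\ip{\partial_t^2q_j}{Z_j}=-M_j\lambda_j\lambda_j''$, because $\|Z_j/\lambda_j\|_2$ is constant. In $v_j$, the smaller cores contribute $O(\vr_j^{10})$. For $j=1$ only $B$ remains, and by \eqref{moments} it gives $M_1\kappa_1\lambda_1^{3/2}$.

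For $j\ge2$ only odd parts contribute. The cores $i\le j-2$ give $O((\vr_j/\vr_i)^{5/2})=O(\vr^2\vr_j^2)$. The adjacent core has
\[
 (q_{j-1})_-=\partial_1\partial_2F_{j-1}(0)\,\lambda_{j-1}^{-5/2}x_1x_2+O(\lambda_{j-1}^{-7/2}r^3).
\]
By \eqref{moments} it gives $M_j\kappa_j(\lambda_j/\lambda_{j-1})^{5/2}+O(\vr^4\vr_j^2)$.

So $\cG_j$ is $-M_j\vr_j^{-2}$ times the left side of the $j$th equation in \eqref{scales}. This system is autonomous in $s$ and vanishes at $\zeta=0$. Its linearization has constant coefficients. Put it in Jordan form. Integrate the modes whose exponents have real part greater than $-a$ from infinity, and the others from a finite time. This inverts $\cG'(0)$ on $\cO(\vr^a)$, since powers of $s$ are absorbed by $\vr^{-\eta}$.

\subsection{The wave and elliptic corrections}
\begin{lemma}\label{lem:outer}
For $f\in\cF^a$ there is $w_0\in\cW^a$ with $\Box w_0=f$.
\end{lemma}
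\begin{proof}
Cut $f$ off to a region where $\vr$ is small. Split it smoothly into dyadic pieces $f_\rho$ supported in $\sqrt{\tau^2+r^2}\asymp\rho$, and put
\[
 w_\rho(\tau,x)=\int\frac{f_\rho(\tau+|x-y|,y)}{4\pi|x-y|}\,dy\qquad(\tau\ge0).
\]
Then $\Box w_\rho=f_\rho$, and $w_\rho$ is supported in $\hat\ell\lesssim\rho$. Let $\sigma=\nu(a+1-\eta)-\frac12$. Since $|\partial_\tau^kf_\rho|\lesssim\rho^{\sigma-k-1/2}r^{-3/2}$, we have $|\partial_\tau^kw_\rho|\lesssim\rho^{\sigma-k}$. In the global case $\sigma<0$, and $w_0=\sum w_\rho$ satisfies
\begin{equation}\label{outer}
 |\partial_\tau^kw_0|\lesssim\hat\ell^{\,\sigma-k}.
\end{equation}

In the finite case choose the integer $n$ with $n-1<\sigma<n$ for all small $\eta$. If $\hat\ell\ll\rho$, only points with $|y|\asymp\rho$ enter the integral. So $w_\rho$ is a free wave there, and its derivatives of order $k$ are $O(\rho^{\sigma-k})$. Its Taylor polynomial $T_\rho$ of degree $n-1$ at the spacetime origin is again a free wave in $\cS$. We have
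\[
 |\partial_\tau^k(w_\rho-T_\rho)|\lesssim\hat\ell^{-k}\rho^\sigma\min\big((\hat\ell/\rho)^n,(\hat\ell/\rho)^{n-1}\big).
\]
Thus $w_0=\sum(w_\rho-T_\rho)$ satisfies \eqref{outer}.

For $r\ge\tau$, \eqref{outer} is the required bound. For $r\le\tau$, rescale to $\tau=1$ and use $\Delta w_0=\partial_\tau^2w_0-f$. This gives $|\Delta w_0|\lesssim\vr^{a+1-\eta}r^{-3/2}$ and $|\Delta(w_0)_-|\lesssim\vr^{a-\eta}r^{-1/2}$, and the same for time derivatives. Apply Lemma~\ref{lem:ell}(ii) with $\kappa=\frac12$ and $\kappa=\frac32$.
\end{proof}

\emph{Property} (C). Take $w_0$ from Lemma~\ref{lem:outer}. By \eqref{parts2} and the hypothesis on $\Phi_\zeta f$, there is $b_j\in\cO(\vr^{a+\delta}\vr_j^2)$ such that $5\chi q_j^4w_0-b_jq_j^4Z_j$ is orthogonal to $Z_j$. This function lies in $\cS$, so by Proposition~\ref{pr:hopf} it is orthogonal to the whole kernel. Lemma~\ref{lem:ell}(i) gives $\phi_j=(\hat\phi_j)_{\lambda_j}\in\cS$ with
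\[
 L_{q_j}\phi_j=5\chi q_j^4w_0-b_jq_j^4Z_j .
\]
The functions $\hat\phi_j$ and $\Delta\hat\phi_j$ are $O(\vr^{a+1-\eta}\vr_j)$, together with their $s$-derivatives. Their odd parts are $O(\vr^{a-\eta}\vr_j^2)$. For $j\ge2$ this holds because $L_P$ preserves parity, and for $j=1$ the two bounds coincide. By Lemma~\ref{lem:ell}(ii) with $\kappa=\frac34$ and $\kappa=\frac74$, the field $\phi_j$ has size $\vr^a\Omega\mu_j^{1/4}$ and its odd part has size $\vr^a\Omega_-\mu_j^{1/4}$.

Hence $w=w_0+\chi\sum\phi_j\in\cW^a$. In $\cL_\zeta w-f$, the terms with $b_j$ lie in $\cF^{a+\delta}$. The time derivatives of $\phi_j$ and the terms supported in $r\asymp\ell$ gain $\xi^2\mu_j^{1/4}\lesssim\vr^{1/4}$. The terms $q_i^4\phi_j$, $i\ne j$, gain $\vr$ by \eqref{elem}. This proves (C).

\subsection{The exact towers}
\begin{proof}[Proof of Theorems~\ref{th:global} and~\ref{th:finite}]
Take $(\zeta,w)$ from Lemma~\ref{lem:iteration}. In the global case $|\nabla_{t,x}w|\lesssim(t+r)^{-2+\eta}r^{-1/2}$. So $\vec w\to0$ in $\cH$, and \eqref{H1} and \eqref{H2} hold.

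In the finite case, multiply $B+w$ by a cutoff, radial in $x$, that equals one near the spacetime origin and has small support. For small $\tau$ the tube is unaffected and \eqref{H2} holds. The residual is now smooth up to $\tau=0$, compactly supported in $x$, and flat at the origin. We make it flat on all of $\{\tau=0\}$. The conditions
\[
 z=z_\tau=0,\qquad\partial_\tau^k\cR(U+z)=0\quad(k\ge0)\qquad\text{on }\{\tau=0,\ x\ne0\}
\]
determine the functions $\partial_\tau^kz(0,\cdot)$ recursively. They have a common compact support. They are flat at $x=0$, because each derivative of $U$ grows at most like a power of $1/\hat\ell$. Borel's lemma gives a smooth compactly supported $z\in\cS$ with these Taylor coefficients. It lies in every $\cW^a$, and we absorb it into $w$. Now \eqref{H1} holds. Since $|\nabla_{t,x}w|\lesssim r^{-1/2}$, the field $B+w$ has a limit in $\cH$ as $\tau\to0$, by dominated convergence.

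It remains to check \eqref{H3}, with $\sigma_j=\eps_j\asymp\vr_j$. Again every bound persists after one application of $D$. The region $r>\ell/2$ contributes $O(\vr_j^{3/2})$ to $\|LZ_j\|_{6/5}$, by H\"older's inequality. On $r<\ell/2$, \eqref{potential} shows that $LZ_j$ has size
\[
 \Big(\vr\xi+\sum_{i\ne j}\mu_i^6\Big)\mu_j^{3/2}\lesssim\vr\vr_j+\vr_j^{6/5}.
\]
So $\|LZ_j\|_{6/5}=o(\vr_j)$. For $j<k$,
\[
 |\ip{LZ_j}{Z_k}|\lesssim\|Z_jZ_k\|_3\lesssim(\vr_k/\vr_j)^{3/2}\le\vr_j\vr_k .
\]

For $j=k$, the $L^3$ norm of $Z_j^2$ outside $A_j\cap\{r<\ell/2\}$ is $O(\vr_j^2)$. Inside that set, $U^4-q_j^4$ equals $4q_j^3v_j$ up to size $\Omega^2$, and this error contributes $\cO(\vr^2\vr_j^2)$. By Lemma~\ref{lem:zone} and parity, the terms of $v_j$ other than $w$ contribute $O(\vr_j^2)$. For $w$, take $\Xi=(\Lambda^2F_j)_{\lambda_j}$, so that $L_{q_j}\Xi=20q_j^3Z_j^2$. By \eqref{parts2},
\[
 20\int\chi q_j^3wZ_j^2=-\ip{f_\zeta}{\chi\Xi}+\cO(\vr^\delta\vr_j^2)=O(\vr_j^2),
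\]
since \eqref{density} holds for $f_\zeta$ with $\eta=0$.

Proposition~\ref{pr:exact} now gives the solution. We have $\|(\chi q_j)_t\|_2+\|\nabla((1-\chi)q_j)\|_2\to0$. Since $\zeta\to0$, the scales may be replaced by the exact powers $c_j\tau^{k_j}$. In the finite case, Remark~\ref{rem:support} gives compactly supported data.
\end{proof}

\end{document}
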